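\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{parskip}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\FF{\mathbb{F}}
\newcommand\QQP{\mathbb{Q}(\sqrt{-p})}
\newcommand\CC{\mathcal{C}}
\newcommand\OO{\mathcal{O}}
\newcommand\LL{\mathcal{L}}
\newcommand\PP{\mathcal{P}}
\newcommand\XX{\mathcal{X}}
\newcommand\FFF{\mathcal{F}}
\newcommand\SSS{\mathcal{S}}
\newcommand\pt{\mathfrak{t}}
\newcommand\aaa{\mathfrak{a}}
\newcommand\bbb{\mathfrak{b}}
\newcommand\yy{\mathfrak{y}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{prop}{Proposition}
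\newtheorem*{condM}{Condition (M)}
\newtheorem*{condG}{Condition (G)}

\title[Class numbers of $\QQP$ divisible by $n$]{Lower bounds for the number of $\QQP$ with class number divisible by $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The density of primes $p$ for which $2^k$ divides the class number $h$ of $\QQP$ is known only for $k\leq 4$. We prove lower bounds that hold for every power of $2$, and more generally for every positive integer $n$. The number of primes $p\leq X$ with $h\equiv n\bmod 2n$ is at least $X^{\kappa/(\log\log X)^2}$ for all large $X$, where $\kappa=\kappa(n)>0$. It also exceeds an explicit power of $X$ for arbitrarily large $X$. The proof detects primes $2$-adically in weighted class number relations, and uses modular Galois representations with large image to control these relations.
\end{abstract}

\maketitle

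\section{Introduction}
For an odd prime $p$, write $\CC$ for the class group of $\QQP$ and $h$ for its order. By genus theory, the $2$-part of $\CC$ is cyclic, and it is non-trivial exactly when $p\equiv 1\bmod 4$. The work of R\'edei \cite{Redei} and of Barrucand and Cohn \cite{BC} gives
$$4|h\Longleftrightarrow p\equiv 1\bmod 8,\qquad 8|h\Longleftrightarrow p\text{ splits completely in }\QQ(\zeta_8,\sqrt{1+i}).$$
Milovic \cite{Mil} found a criterion for $16|h$ when $p=a^2+b^4$ with $b$ even. Adapting the theorem of Friedlander and Iwaniec \cite{FI}, he deduced that each of the congruences $h\equiv 0$ and $h\equiv 8\bmod 16$ holds for $\gg X^{3/4}/\log X$ primes $p\leq X$. Koymans and Milovic \cite{KM} obtained the density of these primes under a conjecture on short character sums, and Koymans \cite{Koy} obtained it unconditionally. This settles the cases $k\leq 4$ of the following prediction of Cohen--Lenstra type.

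\begin{conjecture}\label{conj}
For every $k\geq 1$, the primes $p$ with $2^k|h$ have density $2^{-k}$.
\end{conjecture}

More is known if the discriminant may have several odd prime factors. Smith \cite{Smith} determined the distribution of the $2^k$-ranks among all imaginary quadratic fields, by a method that needs many ramified primes. With two odd ramified primes, the circle method gives class numbers divisible by any even integer \cite{BL} and cyclic $2$-class groups of any order \cite{DMW}.

In this paper we count the primes $p$ for which $h$ has a prescribed $2$-part and a prescribed odd divisor. For $n\geq 1$, let
$$T(n)=\{p\text{ odd prime}:\ \CC\text{ has a cyclic subgroup of order }n\text{ and odd index}\},$$
and let $T(n,X)$ be the number of elements of $T(n)$ up to $X$. Every $p\in T(n)$ satisfies $h\equiv n\bmod 2n$, and the converse holds if $n$ is a power of $2$. The results above give the density of $T(n)$ for $n=1,2,4,8$. We know of no published lower bound for the growth of $T(n,X)$ for any other $n$.

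\begin{theorem}\label{main}
Let $n$ be a positive integer.

(i) There is a constant $\kappa=\kappa(n)>0$ such that, for all sufficiently large $X$,
$$T(n,X)\geq X^{\kappa/(\log\log X)^2}.$$

(ii) If $\delta<\gcd(n,4)/(2n)$, then
$$\sum_{p\in T(n)}p^{-\delta}=\infty.$$
In particular, for each such $\delta$ we have $T(n,X)\geq X^{\delta}$ for arbitrarily large $X$.
\end{theorem}

Thus for $k\geq 2$ the exponent in part (ii) for the primes with $2^k\|h$ is $2^{1-k}$. The case $n=3$ and class field theory give the following.

\begin{corollary}
The number of primes $p\leq X$ such that $-p$ is the discriminant of a cubic field is at least $X^{\kappa(3)/(\log\log X)^2}$ for all large $X$. For every $\varepsilon>0$, it is at least $X^{1/6-\varepsilon}$ for arbitrarily large $X$.
\end{corollary}

These bounds are unconditional, but they are far below the expected order $X/\log X$. We do not prove Conjecture \ref{conj} for any $k\geq 5$, and we do not obtain a fixed power of $X$ for all large $X$.

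Theorem \ref{main} will be deduced from a proposition which attaches a prime in $T(n)$ to every member of a large set of squarefree integers.

\begin{prop}\label{cover}
Let $n\geq 1$ and $j=n/\gcd(n,2)$. There exist a Galois number field $M$ containing $\sqrt{-1}$, conjugacy classes $C_1,C_2,\ldots$ of $\Gal(M/\QQ)$, and an infinite set $\SSS$ of positive integers with bounded gaps, with the following property. Let $s\in\SSS$, let $y_1,\ldots,y_s$ be distinct primes unramified in $M$ with Frobenius classes $C_1,\ldots,C_s$, and put $y=y_1\cdots y_s$. Then there is a prime $p\in T(n)$, unramified in $M$, such that
\begin{itemize}
\item $5\leq p<4y^j$, and
\item $\QQP$ has an integral ideal of norm $y$ whose $n$-th power is principal.
\end{itemize}
\end{prop}

The prime $p$ comes from a solution of $x^2+pz^2=2y^j$ or $x^2+pz^2=4y^j$. We find it without a sieve. The class number of every field attached to such an equation is divisible by the $2$-part of $n$, and by genus theory the quotient can be odd only for a field of the form $\QQP$. It therefore suffices to show that some weighted sum of these quotients is odd. Such sums are Fourier coefficients of modular forms.

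Several ingredients come from elsewhere. Hartung \cite{Har} used class number relations to prove indivisibility of class numbers, and Wiles \cite{Wiles} combined trace formulas with Galois representations for the same purpose. Auxiliary primes that certify the order of an ideal class go back to Yamamoto \cite{Yam}. We force large Galois images with the good dihedral primes of Khare and Wintenberger \cite{KW}. Lemma \ref{spacing} is the spacing argument of Ellenberg and Venkatesh \cite{EV}, and Lemma \ref{inert} follows Linnik's use of the large sieve for the least quadratic non-residue.

Section 2 contains the algebraic preliminaries. Section 3 derives Theorem \ref{main} from Proposition \ref{cover}, which is proved in Sections 4--6.

\section{Sums of class numbers}
Throughout the paper we write $n=2^kr$ with $r$ odd, and we put
$$c=\gcd(n,2),\qquad m=2^k/c,\qquad j=mr=n/c.$$
The letter $\ell$ denotes a prime, $\sigma$ is the sum-of-divisors function, and $v_2$ is the $2$-adic valuation.

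\subsection{Weighted sums}
For an odd positive integer $N$, let
$$\XX(N)=\{x\in\ZZ:\ x>0,\ x\equiv c\bmod 2c,\ x^2<4cN\}.$$
To $x\in\XX(N)$ we attach
$$D=4cN-x^2,\qquad K=\QQ(\sqrt{-D}),\qquad \gamma=\frac{x+\sqrt{-D}}{2},\qquad \beta=\gamma/\overline{\gamma}.$$
Then $\gamma$ is an algebraic integer of trace $x$ and norm $cN$. The number $\tau=x^2/(cN)$ satisfies
\begin{equation}\label{tau}
\tau=\beta+\beta^{-1}+2,\qquad \tau(\tau-4)=-D\left(\frac{x}{cN}\right)^2.
\end{equation}
Let $\Delta$, $\chi$, $h_K$ and $w_K$ be the discriminant, the quadratic character, the class number and the number of roots of unity of $K$, and write $-D=\Delta z^2$. We have $D\equiv 3\bmod 8$ if $c=1$, and $D\equiv 4\bmod 16$ if $c=2$. So $z$ is odd, and if $c=2$ then $\Delta=-4d$ with $d\equiv 1\bmod 4$. In both cases $K$ has a unique integral ideal $\pt$ of norm $c$.

The Hurwitz class number is given by
\begin{equation}\label{hurwitz}
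H(D)=\frac{2h_K}{w_K}\prod_{\ell^b\|z}\left(\sigma(\ell^b)-\chi(\ell)\sigma(\ell^{b-1})\right),
\end{equation}
with the convention $\sigma(\ell^{-1})=0$ (see \cite{Cohen}). By Gauss's three squares theorem, $D$ has exactly $(24/c)H(D)$ representations as a sum of three squares.

Let $Q$ be odd and let $\phi:\ZZ/Q\ZZ\rightarrow\ZZ$ be a function, which we call a \textit{weight}. For $N$ coprime to $2Q$, define
$$a(N)=\sum_{x\in\XX(N)}\phi(\tau)H(D),$$
and put $a(N)=0$ if $N$ is not an integer.

Let $\OO$ be the ring of Hurwitz quaternions, with reduced trace $\tr$ and reduced norm $\nr$, and let $\OO(N)$ be the set of its elements of norm $N$. The elements of $\OO(cN)$ with trace $\pm x$ correspond, for each sign, to the representations of $D$ as a sum of three squares. Hence
\begin{equation}\label{quat}
\frac{48}{c}\,a(N)=\sum_{\alpha\in\OO(cN)}\Phi(\alpha),
\end{equation}
where $\Phi(\alpha)=\phi\big((\tr\alpha)^2/\nr\alpha\big)$ if $\tr\alpha\equiv c\bmod 2c$, and $\Phi(\alpha)=0$ otherwise.

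\subsection{Relations in the class group}
For $e\geq 1$ and squarefree $y$ coprime to $2Q$, define
$$b_e(y)=\sum_{d|y}\mu(d)\,d\,a(y^e/d^2).$$

\begin{lemma}\label{expand}
We have
\begin{equation}\label{be}
b_e(y)=\sum_{x\in\XX(y^e)}\phi(\tau)\frac{2h_K}{w_K}\nu(x),\qquad \nu(x)=\prod_{\ell}\nu_\ell,
\end{equation}
where
$$\nu_\ell=\begin{cases}1-\chi(\ell)&\text{if }e\geq 2\text{ and }\ell|\gcd(x,y),\\ \sigma(\ell^b)-\chi(\ell)\sigma(\ell^{b-1}),\ \ \ell^b\|z,&\text{otherwise.}\end{cases}$$
Suppose that $\nu(x)\neq 0$, and let $y'$ be the product of the prime factors of $y$ that are inert in $K$. Then no split prime factor of $y$ divides $x$, and
\begin{equation}\label{relation}
(\gamma)=\pt\,\yy^e\,(y'^{\,e/2})
\end{equation}
for an integral ideal $\yy$ of norm $y/y'$. If $e$ or $\nu(x)$ is odd, then $y'=1$.
\end{lemma}

\begin{proof}
Multiplication by $d$ identifies $\XX(y^e/d^2)$ with the multiples of $d$ in $\XX(y^e)$, and it preserves $\tau$. So for $e\geq 2$ the total coefficient of $\phi(\tau)$ at $x$ is $\sum_{d|\gcd(x,y)}\mu(d)dH(D/d^2)$. Formula \eqref{be} now follows from \eqref{hurwitz} and the identity $\sigma(\ell^b)-\ell\sigma(\ell^{b-1})=1$. For $e=1$ it is immediate.

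Let $\ell|y$, so that $\ell^e$ exactly divides the norm of $\gamma$. If $\ell$ is inert, then $e$ is even, the $\ell$-part of $(\gamma)$ is $(\ell^{e/2})$, and $\nu_\ell=2$. If $\ell$ splits and divides $x$, then a prime above $\ell$ divides both $\gamma$ and $\overline{\gamma}=x-\gamma$. Hence $\ell|\gamma$, $e\geq 2$ and $\nu_\ell=0$. In the remaining cases exactly one prime above $\ell$ divides $\gamma$, and it has norm $\ell$.
\end{proof}

The next lemma is our means of detecting primes.

\begin{lemma}\label{genus}
Suppose that $m|e$, and consider a term of \eqref{be} with $\nu(x)\neq 0$ and $w_K=2$. Then $2^k|h_K$. If $2^k\|h_K$, then $K=\QQP$ for an odd prime $p$.
\end{lemma}

\begin{proof}
If $k=0$, then $\Delta$ is odd and the claim is genus theory. Let $k\geq 1$. Then $\Delta=-4d$ with $d\geq 5$, so the class of $\pt$ has order $2$. By \eqref{relation} this class is an $m$-th power, so there is a class of order $2m=2^k$. If $2^k\|h_K$, the $2$-class group is therefore cyclic, and $d$ is prime by genus theory.
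\end{proof}

\subsection{A first prime}
We need one explicit term of the smallest possible valuation.

\begin{prop}\label{seed}
There is an $x_0\in\XX(3^m)$, not divisible by $3$, such that $D_0=4c\cdot 3^m-x_0^2$ satisfies $v_2(H(D_0))=k$ and $\QQ(\sqrt{-D_0})=\QQ(\sqrt{-p_0})$ for a prime $p_0\geq 5$.
\end{prop}

\begin{proof}
For $k=0$ take $x_0=1$ and $D_0=11$. For $k=1$ take $x_0=2$ and $D_0=20$.

Let $k\geq 2$, so that $c=2$ and $m$ is even, and take $Q=1$ and $\phi=1$. The set $\OO(2N)$ consists of the $24\sigma(N)$ representations of $2N$ as a sum of four squares. Each has exactly two odd coordinates, so half of them have trace $2\bmod 4$. By \eqref{quat} we get $a(N)=\sigma(N)/2$, and hence $b_m(3)=(3^m+1)/2$.

The prime $3$ is inert in $\QQ(i)$. By \eqref{relation}, the only non-zero term of \eqref{be} with $K=\QQ(i)$ has $\gamma=3^{m/2}(1+i)$, and it contributes $\frac12\cdot 2=1$. The other terms add up to $(3^m-1)/2$, which has valuation $v_2(m)+1=k$. By Lemma \ref{genus}, one of them has $2^k\|h_K$, $\nu(x)$ odd, and $K=\QQ(\sqrt{-p_0})$. Here $p_0\equiv 1\bmod 4$, so $3$ is unramified in $K$. By Lemma \ref{expand}, the prime $3$ splits and does not divide $x$. Therefore $H(D)=h_K\nu(x)$ has valuation $k$.
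\end{proof}

\section{Proof of Theorem 1}
We fix $M$, $C_i$ and $\SSS$ as in Proposition \ref{cover}. All constants in this section may depend on them and on $n$. Let $\PP$ be the set of primes $p\geq 5$ in $T(n)$ that are unramified in $M$, and let $\chi_p$ be the quadratic character of $\QQP$. We say that $p\in\PP$ \textit{covers} $y$ if the two conclusions of Proposition \ref{cover} hold. The plan is to show that a sparse set of primes cannot cover all the integers $y$ in that proposition.

For a conjugacy class $C$ of $\Gal(M/\QQ)$, let $\LL(C,Y)$ be the set of unramified primes in $(Y/2,Y]$ with Frobenius class $C$. By the \v{C}ebotarev density theorem, $|\LL(C,Y)|\gg Y/\log Y$ for large $Y$.

\begin{lemma}\label{spacing}
Let $p\in\PP$ and let $\bbb$ be an ideal of $\QQP$. There are at most $2^k$ integral ideals $\aaa$ of odd squarefree norm less than $(p/4)^{1/(2r)}$ for which $(\aaa\bbb)^n$ is principal.
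\end{lemma}

\begin{proof}
The class of $(\aaa\bbb)^r$ lies in the $2$-part of $\CC$, which has order $2^k$. Suppose that $\aaa_1$ and $\aaa_2$ give the same class. Then $(\aaa_1\overline{\aaa}_2)^r$ is principal of norm less than $p/4$, so it has a rational generator. Hence $\aaa_1\overline{\aaa}_2=\overline{\aaa}_1\aaa_2$. Each $\aaa_i$ has squarefree norm prime to $2p$, so it is coprime to its conjugate. It follows that $\aaa_1=\aaa_2$.
\end{proof}

\subsection{Proof of part (ii)}
We use the Siegel--Walfisz theorem for \v{C}ebotarev classes, which is contained in \cite{MM}. It says that if $M\cap\QQ(\zeta_d)=\QQ$ and $d\leq(\log Y)^A$, then $\LL(C,Y)$ is equidistributed among the reduced classes modulo $d$, with error $O_{A,A'}(Y(\log Y)^{-A'})$ for any $A'$. For $p\in\PP$, the character $\chi_p$ is either $(\cdot/p)$ or its product with the character of conductor $4$. The latter character is constant on $\LL(C,Y)$, because $\sqrt{-1}\in M$. Hence
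\begin{equation}\label{SW}
\sum_{\ell\in\LL(C,Y)}\chi_p(\ell)\ll_A\frac{|\LL(C,Y)|}{\log Y}\qquad\text{for }p\in\PP,\ p\leq(\log Y)^A.
\end{equation}

Fix $\vartheta>1$ and $\varepsilon>0$. Put $Y_i=Y_0^{\vartheta^i}$ and $\LL_i=\LL(C_i,Y_i)$. We take $Y_0\geq 3$ so large that the sets $\LL_i$ are disjoint and $|\LL_i|\geq Y_i^{1/\vartheta}$. Let $Z_u=Y_1\cdots Y_u$, so that $Z_0=1$ and $Z_{u+1}=Y_1Z_u^{\vartheta}$.

Choose $y_i\in\LL_i$ independently and uniformly at random, and let $P_s(p)$ be the probability that $p$ covers $y_1\cdots y_s$. Proposition \ref{cover} gives
\begin{equation}\label{total}
\sum_{p\in\PP}P_s(p)\geq 1\qquad\text{for all }s\in\SSS.
\end{equation}

Let $e_i(p)\in[0,2]$ be the expected value of $1+\chi_p(y_i)$, which is the number of ideals of norm $y_i$. By \eqref{SW}, we have $e_i(p)=1+O_A(\vartheta^{-i})$ for all but at most $\log p/(A\log\vartheta)$ indices $i$. Taking $A$ large, we see that the product of the $e_i(p)$ over any finite set of indices is $\ll p^{\varepsilon}$.

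Suppose that $P_s(p)>0$, so that $p<4Z_s^j$. Let $u\in\{0,\ldots,s\}$ be maximal with $Z_u<(p/4)^{1/(2r)}$. If $u=s$, then $Z_u\gg p^{1/j}$. If $u<s$, then $Z_u^{\vartheta}\gg p^{1/(2r)}$. In either case
$$Z_u\gg p^{\delta_0/\vartheta},\qquad\text{where }\delta_0=\min\left(\frac1j,\frac1{2r}\right)=\frac{\gcd(n,4)}{2n}.$$
Fix $y_{u+1},\ldots,y_s$ and an ideal $\bbb$ of norm $y_{u+1}\cdots y_s$. By Lemma \ref{spacing}, at most $2^k$ tuples $(y_1,\ldots,y_u)$ admit an ideal $\aaa$ of norm $y_1\cdots y_u$ with $(\aaa\bbb)^n$ principal. Therefore
$$P_s(p)\leq 2^kZ_u^{-1/\vartheta}\prod_{u<i\leq s}e_i(p)\ll p^{-\delta_0/\vartheta^2+\varepsilon},$$
uniformly in $s$. Given $\delta<\delta_0$, we choose $\vartheta$ and $\varepsilon$ so that this is $\ll p^{-\delta}$.

If $p$ covers $y_1\cdots y_s$, then no $y_i$ is inert in $\QQP$. So \eqref{SW} shows that $P_s(p)\rightarrow 0$ as $s\rightarrow\infty$, for each fixed $p$. If $\sum_{p\in\PP}p^{-\delta}$ were finite, dominated convergence would contradict \eqref{total}. This proves the first assertion of part (ii). The second follows by applying the first to an exponent between $\delta$ and $\delta_0$.

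\subsection{Small inert primes}
For part (i) we must keep $y$ small, so we choose its prime factors one at a time.

\begin{lemma}\label{inert}
There is a constant $\eta\in(0,1)$ with the following property. Let $P$ be sufficiently large, let $p_1,\ldots,p_R$ be distinct elements of $\PP$ not exceeding $P$, with $R\geq 1$, and let $C$ be a conjugacy class of $\Gal(M/\QQ)$. Then there is a prime $\ell$, unramified in $M$ and with Frobenius class $C$, such that $\chi_{p_i}(\ell)=-1$ for at least $\eta R$ indices $i$ and
$$\log\ell\ll\frac{\log P\,\log\log P}{\log 2R}.$$
\end{lemma}

\begin{proof}
Let $R\geq 6$ and $\LL=\LL(C,Y)$, and put $S_i=\sum_{\ell\in\LL}\chi_{p_i}(\ell)$. Suppose that each $\ell\in\LL$ has $\chi_{p_i}(\ell)=-1$ for fewer than $R/4$ indices. Then $\sum_i\chi_{p_i}(\ell)\geq R/2-1\geq R/3$, and H\"older's inequality gives
\begin{equation}\label{holder}
\sum_{i\leq R}|S_i|^{2u}\geq R\,(|\LL|/3)^{2u}\qquad\text{for all integers }u\geq 1.
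\end{equation}
We compare this with the large sieve inequality
$$\sum_{d\leq V}\ \sideset{}{^*}\sum_{\psi\bmod d}\Big|\sum_{a\leq U}\xi_a\psi(a)\Big|^2\leq(U+V^2)\sum_{a\leq U}|\xi_a|^2,$$
where $\psi$ runs over primitive characters. If $\xi_a$ is supported on integers with no prime factor up to $V$, the inequality remains true with the extra factor $\log(V/d)$ on the left \cite[Th\'eor\`eme 8]{Bom}. The $\chi_{p_i}$ are distinct primitive characters of conductor at most $4P$.

First let $R\geq(\log P)^2$. Take $u=\lfloor\log R/(2\log\log P)\rfloor$ and $Y=P^{4/u}$. Since $R\leq P$, we have $Y\geq(\log P)^8$. The large sieve, applied to $S_i^u$, bounds the left side of \eqref{holder} by $2Y^uu!\,|\LL|^u$. Hence
$$R\leq 2(9uY/|\LL|)^u\leq(c_1\log P)^u$$
for a constant $c_1$. For large $P$ this contradicts $(\log P)^{2u}\leq R$. So some $\ell\leq Y$ is inert in at least $R/4$ of the fields, and $\log Y$ satisfies the stated bound.

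If $R<(\log P)^2$, it is enough to find $\ell\leq P^{O(1)}$. Take $u=1$, $Y=P^4$ and $V=P^2$. The second form of the large sieve bounds the left side of \eqref{holder} by $2Y|\LL|/\log(P/4)\ll|\LL|^2$. This is a contradiction once $R$ exceeds a constant $R_0\geq 6$.

Finally, let $R\leq R_0$. By \cite[Theorem 1.1]{LMO}, every conjugacy class in the Galois group of a Galois number field $F\neq\QQ$ is the Frobenius class of an unramified prime $\ell\leq 2|\mathrm{disc}\,F|^{A_0}$, where $A_0$ is absolute. The field $F=M(\sqrt{-p_1})$ has group $\Gal(M/\QQ)\times\ZZ/2\ZZ$ and discriminant $P^{O(1)}$. We obtain $\ell\leq P^{O(1)}$ in the class $C$ with $\chi_{p_1}(\ell)=-1$. The lemma follows with $\eta=1/R_0$.
\end{proof}

\subsection{Proof of part (i)}
Let $R$ be the number of elements of $\PP$ up to $X$. By part (ii), $R\rightarrow\infty$ with $X$. Put $Y=R^{2+1/\eta}$ and $P=4Y^{2r}$. We construct an integer $y$ that is not covered by any $p\leq X$.

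Begin with the list of all $p\in\PP$ with $p\leq\min(P,X)$. At the $i$-th step, apply Lemma \ref{inert} to the list and the class $C_i$. Call the resulting prime $y_i$, and delete from the list every $p$ with $\chi_p(y_i)=-1$. The primes $y_i$ are distinct, since each of them deletes a prime that the earlier ones did not. The list is empty after $t\leq 1+\eta^{-1}\log R$ steps. Its size just before step $t-i$ is at least $(1-\eta)^{-i}$, so
\begin{equation}\label{size}
\sum_{i\leq t}\log y_i\ll\log P\,\log\log P\sum_{0\leq i<t}\frac1{i+1}\ll\log R\,(\log\log R)^2.
\end{equation}

Let $s$ be the least element of $\SSS$ greater than $t$, so that $s=t+O(1)$. Choose further distinct primes $y_i\in\LL(C_i,Y)$ for $t<i<s$. It remains to choose $y_s\in\LL(C_s,Y)$. Let $p\in\PP$ with $P<p\leq X$. There are at most $2^{s-1}$ ideals of norm $y_1\cdots y_{s-1}$ in $\QQP$, and $Y<(p/4)^{1/(2r)}$. By Lemma \ref{spacing}, the prime $p$ covers $y_1\cdots y_s$ for at most $2^{k+s-1}$ choices of $y_s$. Allowing also for the primes already used, we must avoid at most
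$$2^{k+s-1}R+s\ll R^{1+1/\eta}$$
values. This is less than $|\LL(C_s,Y)|$ for large $R$, so a suitable $y_s$ exists.

No prime $p\leq X$ covers $y=y_1\cdots y_s$. By Proposition \ref{cover} some prime does, and so $X<4y^j$. Now \eqref{size} gives
$$\log X\ll\log R\,(\log\log R)^2\leq\log R\,(\log\log X)^2.$$
This completes the proof of Theorem \ref{main}.

\section{Overview of the proof of Proposition 1}
We choose a weight $\phi$ with three purposes. It isolates the term of Proposition \ref{seed} in $b_m(3)$. It prevents $\beta$ from being an $\ell$-th power for any $\ell|r$. It also forces the modular forms behind $a(N)$ to have large Galois image, which will let us pass from the exponent $m$ to the exponent $j=mr$.

\subsection{Choice of the weight}
Let $x_0$, $D_0$ and $p_0$ be as in Proposition \ref{seed}, with associated $K_0$, $\beta_0$ and $\tau_0$. Since $3\nmid x_0$, the element $\beta_0$ has valuation $\pm m$ at the primes above $3$. Let $\ell|r$. Then $\beta_0$ is not an $\ell$-th power in $K_0$. It is not one in $K_0(\zeta_\ell)$ either, because this extension has degree prime to $\ell$. By the \v{C}ebotarev density theorem, there are infinitely many primes $q_\ell\equiv 1\bmod\ell$ that split in $K_0$ and are such that $\beta_0$ is not an $\ell$-th power modulo some prime above $q_\ell$.

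Let $Q_0>1$ be a squarefree integer that is divisible by such a prime $q_\ell$ for each $\ell|r$, and whose prime factors all exceed $4c\cdot 3^m$. Choose a prime $L>\max(r^2+1,Q_0)$. By Dirichlet's theorem there is a prime $q$ with
\begin{equation}\label{q}
q\equiv 1\bmod 24Q_0,\qquad q\equiv-1\bmod L,\qquad\left(\frac{q}{p_0}\right)=-1.
\end{equation}
Put $Q=Q_0q$.

Let $U$ be the subgroup of order $q+1$ of $\FF_{q^2}^{\times}$. The prime $q$ is inert in $K_0$, so $\beta_0$ reduces to an element $u_0\in U$. Since $q\nmid x_0D_0$, equation \eqref{tau} shows that $u_0\neq\pm1$. As $L\geq 5$, we can choose $\zeta\in U$ of order $L$ such that $u_1=u_0\zeta$ is different from $1$, $-1$ and $u_0^{-1}$. Then $\tau_1=u_1+u_1^{-1}+2\in\FF_q$ differs from $\tau_0$ modulo $q$. For the rest of the paper, the weight is
$$\phi(\tau)=\begin{cases}1&\text{if }\tau\equiv\tau_0\bmod Q_0\text{ and }\tau\equiv\tau_0\bmod q,\\-1&\text{if }\tau\equiv\tau_0\bmod Q_0\text{ and }\tau\equiv\tau_1\bmod q,\\0&\text{otherwise.}\end{cases}$$
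Since $Q_0>4c\cdot 3^m$, the only $x\in\XX(3^m)$ with $\phi(\tau)\neq 0$ is $x_0$. Hence $b_m(3)=H(D_0)$, and
\begin{equation}\label{seedval}
v_2(b_m(3))=k.
\end{equation}

\begin{lemma}\label{support}
Let $N$ be coprime to $2Q$, and let $x\in\XX(N)$ satisfy $\phi(\tau)\neq 0$. Then $K$ is ramified at a prime not dividing $6Q$, and in particular $w_K=2$. Moreover, $\beta$ is not an $\ell$-th power in $K$ for any $\ell|r$.
\end{lemma}

\begin{proof}
Modulo $q$ we have $\tau(\tau-4)=(u_i-u_i^{-1})^2$ for $i=0$ or $1$. This is a non-square in $\FF_q$, so $q$ is inert in $K$ by \eqref{tau}. By \eqref{q}, the prime $q$ splits in every quadratic field that is unramified at the primes not dividing $6Q_0$. This proves the first claim.

Let $\ell|r$, and let $v\in\FF_{q_\ell}$ be a reduction of $\beta_0$ that is not an $\ell$-th power. Then $v\neq\pm1$, so $\tau(\tau-4)\equiv(v-v^{-1})^2$ is a non-zero square modulo $q_\ell$. Hence $q_\ell$ splits in $K$. By \eqref{tau}, the element $\beta$ reduces to $v$ or $v^{-1}$ at a prime above $q_\ell$, and neither is an $\ell$-th power in $\FF_{q_\ell}$.
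\end{proof}

\subsection{Two conditions}
Fix an isomorphism $\mathbb{C}\cong\overline{\QQ}_2$. Let $\Gamma$ be the Galois group of the maximal extension of $\QQ$ unramified outside $2Q\infty$. Let $f=\sum a_f(N)e^{2\pi iNz}$ be a newform of weight $2$ and trivial character, whose level is divisible only by primes dividing $2Q$. Its $2$-adic representation $\rho_f:\Gamma\rightarrow\GL_2(\overline{\QQ}_2)$ has as determinant the cyclotomic character $\epsilon:\Gamma\rightarrow\ZZ_2^{\times}$, and $\tr\rho_f(\Frob_\ell)=a_f(\ell)$ for $\ell\nmid 2Q$. The semisimplified reduction $\overline{\rho}_f$ takes values in $\SL_2(\overline{\FF}_2)$. In Section 5 we prove the following modularity statement.

\begin{condM}
There are a finite set $\FFF$ of such newforms and constants $c_f$ with
$$a(N)=\sum_{f\in\FFF}c_fa_f(N)\qquad\text{for all }N\text{ coprime to }2Q.$$
For each $f\in\FFF$, the image of $\overline{\rho}_f$ is conjugate to $\SL_2(\FF_{2^d})$ for some $d=d_f\geq 2$ with $2^d>r^2$.
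\end{condM}

Choose a finite extension $E/\QQ_2$ that contains the $c_f$ and the roots of unity of order $4^{d_f}-1$, and such that each $\rho_f$, after conjugation, takes values in $\GL_2(\OO_E)$. Let $W$ be the ring of integers of the maximal unramified subextension of $E$. For $g\in\Gamma$, put
$$t(g)=(\tr\rho_f(g))_{f\in\FFF}\in\OO_E^{\FFF}.$$
Let $A$ be the unital $W$-subalgebra of $\OO_E^{\FFF}$ generated by the elements $t(g^j)$ with $g\in\Gamma$. It is a finitely generated $W$-module. In Section 6 we prove that these generators suffice in the following sense.

\begin{condG}
The elements $t(g^j)$ generate the unit ideal of $A$. Moreover, $t(g^m)\in A$ for every $g\in\Gamma$.
\end{condG}

\subsection{From conditions (M) and (G) to Proposition 1}
Define $\lambda:E^{\FFF}\rightarrow E$ by $\lambda(v)=\sum_fc_fv_f$. The Hecke relations give $a_f(\ell^e)-\ell a_f(\ell^{e-2})=\tr\rho_f(\Frob_\ell^e)$, where $a_f(\ell^{-1})=0$. So for distinct primes $y_i\nmid 2Q$, condition (M) yields
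\begin{equation}\label{trace}
b_e(y_1\cdots y_s)=\lambda\big(t(\Frob_{y_1}^e)\cdots t(\Frob_{y_s}^e)\big).
\end{equation}

Call a product $\Pi=t(g_1^j)\cdots t(g_s^j)$ a \textit{word} of length $s\geq 0$. By Lemmas \ref{genus} and \ref{support}, every term of $b_j(y)$ in \eqref{be} is divisible by $2^k$. By \eqref{trace}, the \v{C}ebotarev density theorem and continuity, we get $\lambda(\Pi)\in 2^k\ZZ_2$ for every word. The words span $A$ over $W$, so $\lambda(A)\subset 2^kW$. Call a word \textit{good} if $\lambda(\Pi)\notin 2^{k+1}W$.

By condition (G) we have $t(\Frob_3^m)\in A$, and its image under $\lambda$ has valuation $k$ by \eqref{seedval} and \eqref{trace}. Hence a good word exists. Also by condition (G), we can write $1=\sum_iw_i\Pi_i$ with $w_i\in W$ and finitely many words $\Pi_i$ of positive length. If $\Pi$ is good, then so is one of the words $\Pi\,\Pi_i$. Repeating this step, we obtain a sequence $g_1,g_2,\ldots$ in $\Gamma$ and an infinite set $\SSS$ with bounded gaps such that $t(g_1^j)\cdots t(g_s^j)$ is good for all $s\in\SSS$.

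The map $g\mapsto t(g^j)\bmod 2A$ is a continuous class function on $\Gamma$ with finitely many values. It therefore factors through $\Gal(M/\QQ)$ for a Galois number field $M$ unramified outside $2Q\infty$. We enlarge $M$ so that it contains $\zeta_{4Q}$, and we let $C_i$ be the class of $g_i$.

Let $y$ be as in Proposition \ref{cover}. By \eqref{trace}, the integer $b_j(y)$ is not divisible by $2^{k+1}$. So some term of \eqref{be} has $\phi(\tau)\neq 0$, $2^k\|h_K$ and $\nu(x)$ odd. By Lemmas \ref{genus} and \ref{support}, we have $K=\QQP$ for a prime $p\nmid 6Q$. Moreover $p\leq D/c^2<4y^j$. Lemma \ref{expand} gives $(\gamma)=\pt\,\yy^j$ with $\yy$ of norm $y$, so $\yy^n=\yy^{cj}$ is principal.

Finally, $(\beta)=\aaa^r$ with $\aaa=(\yy/\overline{\yy})^m$. Suppose that $\aaa^{r/\ell}$ is principal for some $\ell|r$. The units of $K$ are $\pm1$ and $\ell$ is odd, so $\beta$ is then an $\ell$-th power, contrary to Lemma \ref{support}. Thus the class of $\aaa$ has order exactly $r$. Since the $2$-part of $\CC$ is cyclic of order $2^k$, we conclude that $p\in T(n)$. This proves Proposition \ref{cover}, subject to conditions (M) and (G).

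\section{Proof of condition (M)}

\subsection{The weight at $q$}
Identify $\OO/q\OO$ with the ring of $2\times 2$ matrices over $\FF_q$. The function $\Phi$ in \eqref{quat} is the product of a function of $\alpha\bmod 4Q_0$ and a class function $\Phi_q$ on $\PGL_2(\FF_q)$. The function $\Phi_q$ equals $1$ on the elliptic conjugacy class with eigenvalue ratio $u_0^{\pm1}$, equals $-1$ on the class with ratio $u_1^{\pm1}$, and vanishes elsewhere. Both classes have centralizers of order $q+1$. So an irreducible character occurs in $\Phi_q$ only if it takes different values on the two classes.

We recall the character table (see \cite[\S 6]{BH}). On the elliptic class with ratio $u\in U$, the principal series characters vanish. The one-dimensional characters and the twists of the Steinberg character depend only on $u$ modulo $U^2$, and $\zeta\in U^2$. The remaining representations are the cuspidal representations $\pi_\theta$, indexed by the characters $\theta$ of $U$ with $\theta^2\neq 1$, and their character value is $-\theta(u)-\theta(u)^{-1}$. Therefore $\Phi_q$ is a linear combination of the characters of those $\pi_\theta$ for which $\theta(\zeta)\neq 1$. The order of such a $\theta$ is divisible by $L$.

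\subsection{Passing to newforms}
Let $B=\OO\otimes\QQ$ and $G=(\OO/4Q\OO)^{\times}/(\ZZ/4Q\ZZ)^{\times}$. The order $\OO$ has class number one. Hence the functions on $\OO^{\times}\backslash G$ are the automorphic forms on $B^{\times}$ of principal level $4Q$ that are trivial at infinity and have trivial central character. For $N$ coprime to $2Q$, the Hecke operator is
$$(T_NF)(g)=\sum_{\alpha\in\OO^{\times}\backslash\OO(N)}F(\alpha g).$$
We apply it to the form $F(g)=\sum_{\omega\in\OO(c)}\Phi(\omega g)$. For odd $N$ we have $\OO(2N)=(1+i)\OO(N)$. So for both values of $c$, equation \eqref{quat} gives
$$\frac{48}{c}\,a(N)=(T_NF)(1).$$

Write $F=\sum_\pi F_\pi$, with non-zero components $F_\pi$ in distinct automorphic representations $\pi$. Under right translation by $\PGL_2(\FF_q)$, the form $F$ generates a sum of representations $\pi_\theta$ with $\theta(\zeta)\neq 1$. Hence each local component $\pi_q$ contains the inflation of such a $\pi_\theta$ to $\GL_2(\ZZ_q)$. It follows that $\pi_q$ is supercuspidal of depth zero, and that its Langlands parameter restricts on inertia to $\psi\oplus\psi^{-1}$, where $\psi$ is a tame character of the same order as $\theta$ (see \cite[\S\S 11, 34]{BH}).

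In particular, $\pi$ is not one-dimensional. The Jacquet--Langlands correspondence \cite{JL} attaches to $\pi$ a newform $f$ of weight $2$ and trivial character, with the same local components at all odd primes. Its level is divisible only by primes dividing $2Q$, and $T_NF_\pi=a_f(N)F_\pi$. This proves the first part of condition (M), with $c_f=cF_\pi(1)/48$.

\subsection{The residual images}
By Carayol's theorem \cite{Car}, the restriction of $\rho_f$ to a decomposition group at $q$ corresponds to $\pi_q$ under the local Langlands correspondence. So $\overline{\rho}_f$ maps the inertia group at $q$ onto a cyclic group of odd order divisible by $L$. In an abelian extension of $\QQ_q$, the ramification index divides $q^b(q-1)$ for some $b$, and $L\nmid q(q-1)$. Hence the image of the decomposition group is not abelian. In particular, the semisimple representation $\overline{\rho}_f$ is irreducible.

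By Dickson's theorem \cite[II.8.27]{Hup}, a finite irreducible subgroup of $\SL_2(\overline{\FF}_2)$ is either dihedral of twice odd order, or conjugate to $\SL_2(\FF_{2^d})$ with $d\geq 2$. Suppose that the image is dihedral. Its cyclic subgroup of index $2$ defines a quadratic field. This field is unramified at $q$, because the inertia group has odd order, so its discriminant divides $8Q_0$. By \eqref{q}, the prime $q$ splits in it. The decomposition group then has cyclic image, which is a contradiction.

The image is therefore conjugate to $\SL_2(\FF_{2^d})$. Since $L$ divides $2^d-1$ or $2^d+1$, we have $2^d\geq L-1>r^2$. This proves condition (M).

\section{Proof of condition (G)}
We use the following standard facts about $\SL_2(\FF_{2^d})$ for $d\geq 2$. The group is simple, and each of its automorphisms is the composite of an inner automorphism and a field automorphism. An element has trace $0$ if and only if its square is $1$. There are elements of order $2^d+1$. The centralizer of a non-trivial element of odd order is cyclic of order $2^d-1$ or $2^d+1$. For $d=d_f$, both of these numbers exceed $r$.

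\subsection{Separating the residual representations}

\begin{lemma}\label{separate}
Let $f,f'\in\FFF$, and suppose that $\tr\overline{\rho}_f(g^j)=\tr\overline{\rho}_{f'}(g^j)$ for all $g\in\Gamma$. Then $\overline{\rho}_f\cong\overline{\rho}_{f'}$.
\end{lemma}

\begin{proof}
In characteristic $2$, the trace of $g^j$ is the $m$-th power of the trace of $g^r$. So the hypothesis holds with $r$ in place of $j$. If $g\in\ker\overline{\rho}_f$, then $\overline{\rho}_{f'}(g^r)$ has trace $0$, and hence $\overline{\rho}_{f'}(g)^{2r}=1$. Thus $\overline{\rho}_{f'}(\ker\overline{\rho}_f)$ contains no element of order $2^{d_{f'}}+1$. It is a normal subgroup of a simple group, so it is trivial. By symmetry, the two kernels are equal.

Consequently $d_f=d_{f'}=d$, and $\tr\overline{\rho}_{f'}=\iota\circ\tr\overline{\rho}_f$ for an automorphism $\iota$ of $\FF_{2^d}$. The trace of $g^r$ is a monic polynomial of degree $r$ in the trace of $g$, and every element of $\FF_{2^d}$ is a trace. So $\iota$ fixes at least $2^d/r>2^{d/2}$ elements. Hence $\iota$ is the identity, and the two irreducible representations have the same trace.
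\end{proof}

The ring $\OO_E^{\FFF}$ is integral over $A$, and $W$ has the same residue field as $E$. So the maximal ideals of $A$ are the kernels of the reductions $v\mapsto\overline{v}_f$, and two of these maps have the same kernel only if they are equal. If $\overline{\rho}_f(g)$ has order $2^{d_f}+1$, then $\tr\overline{\rho}_f(g^j)\neq 0$. Thus no maximal ideal contains all the $t(g^j)$, which is the first part of condition (G).

Since $A$ is finite over $W$, it is a product of complete local rings. By Lemma \ref{separate}, the factors correspond to the isomorphism classes of the $\overline{\rho}_f$. We may prove the second part of condition (G) one factor at a time. So from now on we assume that $A$ is local and that all the $\overline{\rho}_f$ are isomorphic to a single $\overline{\rho}$, with image $\SL_2(\FF_{2^d})$.

\subsection{Extracting $r$-th roots}
Replace $\Gamma$ by its image in $\prod_f\GL_2(\OO_E)$. The kernel of $\overline{\rho}$ is then a pro-$2$ group. Let $g\in\Gamma$, and write $g=sv$, where $s$ and $v$ commute, $s$ has finite odd order, and $v$ topologically generates a pro-$2$ group. If $s=1$, then $g=g_1^r$ for some $g_1\in\Gamma$, and $t(g^m)=t(g_1^j)\in A$.

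Suppose that $s\neq 1$. The eigenvalues of $\rho_f(s)$ are roots of unity $\omega,\omega^{-1}\in W$ of odd order. They have distinct reductions, and they do not depend on $f$. Hence the centralizer $Z$ of $s$ in $\Gamma$ is abelian, and $\rho_f|_Z=\alpha_f\oplus\epsilon\alpha_f^{-1}$, where $\alpha_f:Z\rightarrow\OO_E^{\times}$ is the character on the $\omega$-eigenline. The reduction of $\alpha_f$ is determined by $\overline{\rho}$, so it does not depend on $f$.

By the Schur--Zassenhaus theorem, $Z$ maps onto the centralizer of $\overline{\rho}(s)$ in $\SL_2(\FF_{2^d})$. So $Z$ contains an element $s_1$ of order $2^d-1$ or $2^d+1$. Then $\xi=\alpha_f(s_1)$ is a root of unity in $W$ of the same order, and it is independent of $f$. Its order is odd and exceeds $r$, so $\xi^j$ and $\xi^{-j}$ have distinct reductions.

Put $u=(\alpha_f(v))_f\in\OO_E^{\FFF}$. Every component of $u$ reduces to $1$, and
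$$(X-\xi^ju^j)(X-\epsilon(v)^j\xi^{-j}u^{-j})=X^2-t\big((s_1v)^j\big)X+\epsilon(v)^j.$$
This polynomial has coefficients in $A$, and its reduction has two simple roots. By Hensel's lemma, it has a root in $A$ with the same reduction as $\xi^j$. By uniqueness in each component, that root is $\xi^ju^j$. Hence $u^j\in A$.

Since $r$ is odd, the same argument applies to the root of $X^r-u^j$ that reduces to $1$. It shows that $u^m\in A$, and $u^m$ is a unit of $A$. Therefore
$$t(g^m)=\omega^mu^m+\epsilon(v)^m\omega^{-m}u^{-m}\in A.$$
This proves condition (G), and completes the proof of Proposition \ref{cover}.

\end{document}
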